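\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{Cube-root current fluctuations\\ for the asymmetric KMP process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the asymmetric KMP process of Carinci, Giardin\`a, Redig and Sasamoto,
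and more generally their thermalized asymmetric Brownian energy process, at
fixed asymmetry and from product initial data. Neither an exact solution nor an
explicit current-carrying stationary measure is known for these models.
We prove that:
(a) the energy flux is strictly concave on an interval of densities
$(0,\rho_*)$, with $0<\rho_*\le\infty$, and piecewise linear beyond it;
(b) at every density where the flux has a non-zero second derivative, the
current across a characteristic has variance $t^{2/3+o(1)}$;
(c) with no hypothesis on the flux, the upper bound holds at almost every density
below $\rho_*$, and the exponent is exact after averaging over any interval of
such densities.
The main step is a diffusive bound on height increments. It follows from an
identity which expresses their growth as a sum of areas of triangles.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations}
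Carinci, Giardin\`a, Redig and Sasamoto \cite{CGRS} used the quantum algebra
$\mathcal U_q(\mathfrak{su}(1,1))$ to build bulk-driven transport models with
duality. One of their main goals was an asymmetric counterpart of the
Kipnis--Marchioro--Presutti (KMP) model of heat conduction \cite{KMP}. For a
driven one-dimensional system with one conserved quantity, the basic question is
whether it obeys Kardar--Parisi--Zhang (KPZ) scaling. If $j(\rho)$ is the flux at
density $\rho$, the prediction is that the current seen from a characteristic
has fluctuations of order $t^{1/3}$ whenever $j''(\rho)\neq0$. In \cite{CGRS} the
question of KPZ behaviour is raised for a zero range degeneration of the models,
and duality is used to compute exponential moments of currents. At fixed
asymmetry these moments are governed by rare events and do not give the size of
typical fluctuations.

In this paper we prove the predicted exponent for the asymmetric KMP process.
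The asymmetry is fixed and need not be small.

\subsection{Models and abbreviations}
We keep the names used in \cite{CGRS}. For $\sigma>0$ and $k>0$,
Th-ABEP$(\sigma,k)$ is the thermalized asymmetric Brownian energy process. In it,
each bond redistributes its energy at the times of a Poisson clock. The case
$k=1/2$ is the asymmetric KMP process AKMP$(\sigma)$. All results hold for every
$\sigma$ and $k$.

\subsection{Earlier work}
The closest result is due to Barraquand and Casini \cite{BCa}. They identified
the KMP model with a random walk in a space-time random environment and proved
convergence to the KPZ equation. In the present language their scaling is one of
vanishing asymmetry, as is that of \cite{CST} for the related ASEP$(q,j)$. If the
bonds are updated in alternating parallel order, the walk is the exactly solvable
Beta random walk of \cite{BCo}. No such structure is known for Poisson clocks.

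The exponent $1/3$ can be obtained without exact formulas by the coupling method
\cite{CG,BCS,BKS}. The method starts from product stationary measures, and this
remains so in its recent general form \cite{KSZ}. According to \cite{KSZ},
preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang (December
2026) report convergence to the directed landscape for planar first and last
passage percolation, under assumptions on the weights. We know these preprints
only through that account. We do not use them and cannot compare their methods
with ours. Regularity of limit shapes in such percolation models is treated in
\cite{OAI,JRS}. In our model the disorder lies partly in the geometry of the
clocks, and the effect of a single update is unbounded.

\subsection{Informal description of main results}
\begin{itemize}
\item[(a)] {\it The flux.} There is $\rho_*\in(0,\infty]$ such that $j$ is
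strictly concave below $\rho_*$ and piecewise linear above it. Every density with
$j''\neq0$ therefore lies below $\rho_*$.
\item[(b)] {\it The exponent $1/3$.} Wherever $j''\neq0$, the current across the
characteristic has fluctuations $t^{1/3+o(1)}$. The upper bound holds at almost
every $\rho<\rho_*$. A matching lower bound holds on average over every interval
of such densities.
\item[(c)] {\it Diffusive increments.} After a long time the height function has
at most diffusive increments, in time and in space. This estimate takes the
place of the product stationary measures.
\end{itemize}
To prove (c) we insert one extra update into the dynamics and move it from the
final time to the initial time. Whenever it passes an update on a neighbouring
site, a signed area changes by the areas of two triangles. These triangles fit,
after translation, into the pieces cut from a decreasing family of convex sets in
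the plane. Their total area is therefore small.

Several ingredients have known sources. The linearization of the dynamics is the
change of variables of \cite{CGRS}, and the linear process is a random average
process \cite{FF}. Moving an update through time is reminiscent of censoring
\cite{PW}. The convex sets are Lorenz zonoids \cite{KM}, and their decrease is a
geometric form of the Karlin--McGregor formula \cite{KMcG}. The a priori
concentration is in the spirit of \cite{Kes,Ale}. Perturbing the environment in a
tube goes back to \cite{NP} and was used for coalescence in \cite{DEP}. The
passage from diffusive increments to the exponent $1/3$ follows the usual scaling
argument, see \cite{Cha}.

We do not obtain a limit law or remove the factor $t^{o(1)}$. We do not exclude
that the measure $j''$ is purely singular, which is why the averaged statement is
included. We also do not decide whether $\rho_*=\infty$. This is close to the
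question of condensation in biased aggregation and chipping models
\cite{MKB,RK}. The non-attractive processes ASIP and ABEP of \cite{CGRS} are not
treated.

\subsection{Organization of the paper}
Section \ref{s:model} defines the process and states the main theorems. Section
\ref{s:apriori} contains a priori estimates. The diffusive bounds are stated in
Section \ref{s:diff} and applied to the current in Section \ref{s:current}. The
area identity, and with it the proof of the diffusive bound in time, is left to
Section \ref{s:area}.

\section{The process Th-ABEP$(\sigma,k)$ on $\Z$}\label{s:model}

\subsection{Definition}
A configuration is $x\in[0,\infty)^{\Z}$. At rate one the bond $(i-1,i)$
redistributes its energy $E=x_{i-1}+x_i$, the new value of $x_{i-1}$ being
\begin{equation}\label{rule}
\frac1{2\sigma}\log\big(1-B+Be^{2\sigma E}\big),\qquad B\sim\mathrm{Beta}(2k,2k).
\end{equation}
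A change of variables shows that this is the rule of \cite[Section 4.3]{CGRS}.

Attach to each $i\in\Z$ a rate one Poisson process on $\R$, whose points carry
independent Beta$(2k,2k)$ marks. We call the points \emph{rings}. A ring
$\alpha=(i,B)$ acts on $Z\in\R^\Z$ by the linear map $S_\alpha$ which replaces
$Z(i)$ by
\[
(S_\alpha Z)(i)=(1-B)Z(i-1)+BZ(i+1)
\]
and fixes the other coordinates. We write $\sum_\alpha$ for a sum over actual
rings, and $\int d\alpha$ for summation over $i$ and expectation over $B$.

Consider a walker that starts from $y$ at time $t$ and runs backward in time. At
each ring $(i,B)$ on its current site it steps right with probability $B$ and left
otherwise. Let $K_{s,t}(y,\cdot)$ be its law at time $s\le t$, given the rings.
Thus $K_{s,t}$ is the ordered product of the $S_\alpha$ over the rings in $(s,t]$.
The walker stays between the two paths which always step left or always step
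right, and each of these makes a Poisson$(t-s)$ number of steps. In particular
every row of $K_{s,t}$ has finite support.

\begin{definition}[Height and current]
Given $x$, put $h_0(0)=0$ and $h_0(i+1)-h_0(i)=2\sigma x_i$. Let
\[
Z_t=K_{0,t}\,e^{h_0},\qquad h_t=\log Z_t,\qquad
x_i(t)=\frac{h_t(i+1)-h_t(i)}{2\sigma},\qquad J(y,t)=-\frac{h_t(y)}{2\sigma}.
\]
\end{definition}
The function $Z_t$ is non-decreasing and $x(t)$ evolves by \eqref{rule}. The
variable $J(y,t)$ is the net energy that has crossed, from left to right, an
observer who moves from the bond $(-1,0)$ to the bond $(y-1,y)$ in time $t$.

\subsection{Main theorems}
We start from $x_i=\rho\,\xi_i$, with $\rho>0$. The $\xi_i\ge0$ are i.i.d.,
non-constant and independent of the rings. They have mean one and finite moments
of all orders.

\begin{theorem}[The flux]\label{t:flux}
For every $\rho>0$, $J(0,t)/t$ converges in probability to a number $j(\rho)$
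which does not depend on the law of $\xi_0$. The function $j$ is concave. There is
$\rho_*\in(0,\infty]$ such that $j$ is strictly concave on $(0,\rho_*)$ and
consists of finitely many linear pieces on $(\rho_*,\infty)$.
\end{theorem}

We say that $j''(\rho)$ exists if the right derivative $j'(\cdot+)$ is
differentiable at $\rho$. This holds for almost every $\rho$. The centred current
across the characteristic is
\[
\bar J_t=J(y_t,t)-t\,j(\rho)+\rho\,y_t,\qquad y_t=\lceil t\,j'(\rho+)\rceil .
\]

\begin{theorem}[KPZ exponent of the current]\label{t:main}
Let $p\ge1$. As $t\to\infty$ the following hold.
\begin{itemize}
\item[a)] If $j''(\rho)$ exists and is not zero, then $\rho<\rho_*$ and
\[
\|\bar J_t\|_p=t^{1/3+o(1)},\qquad \Var\bar J_t=t^{2/3+o(1)} .
\]
\item[b)] If $\rho<\rho_*$ and $j''(\rho)$ exists, then
$\|\bar J_t\|_p\le t^{1/3+o(1)}$.
\item[c)] For every compact interval $I\subset(0,\rho_*)$ of positive length,
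\[
\int_I\big(\Var\bar J_t\big)^{3/2}\,d\rho=t^{1+o(1)} .
\]
\end{itemize}
\end{theorem}

\subsection{Polymers and ordering}
The \emph{polymer} from $(y,t)$ is the backward walker $(Y_s)_{0\le s\le t}$
reweighted by $Z_0(Y_0)/Z_t(y)$. We write $\Q$ for its law and expectation, given
the rings and $Z_0$. Its marginal at time $s$ is $K_{s,t}(y,z)Z_s(z)/Z_t(y)$. It is
a Markov chain in backward time. At a ring $\alpha=(i,B)$ it steps right with
probability
\begin{equation}\label{Bhat}
\hat B_\alpha=B\,Z(i+1)/(S_\alpha Z)(i)\ \ge B,
\end{equation}
where $Z$ is the configuration just before the ring. These probabilities do not
depend on $(y,t)$.

The \emph{flat solution} of slope $\theta>0$ is $h^\theta_t=\log Z^\theta_t$, with
$h^\theta_0(z)=\theta z$. It corresponds to the density $\rho=\theta/2\sigma$. For
its polymer and for real $\lambda,u$,
\begin{equation}\label{chernoff}
\Q\big(\lambda(Y_0-y)\ge u\big)\le
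\exp\big(h^{\theta+\lambda}_t(y)-h^\theta_t(y)-\lambda y-u\big).
\end{equation}

\begin{lemma}[Ordering]\label{l:order}
Write $K=K_{0,t}$. For $y<y'$ and $z<z'$,
\begin{equation}\label{tp}
K(y,z)K(y',z')\ge K(y,z')K(y',z).
\end{equation}
Consequently, for two solutions driven by the same rings, the inequality
\[
h_t(y')-h_t(y)\le\tilde h_t(y')-\tilde h_t(y)+\delta
\]
holds in each of the following cases:
\begin{itemize}
\item[i)] $\tilde h_0-h_0$ is non-decreasing, and $\delta=0$;
\item[ii)] for some $z_1$, the $h$-polymer from $y'$ has $\Q(Y_0\le z_1)\ge\frac12$,
the $\tilde h$-polymer from $y$ has $\Q(Y_0\ge z_1)\ge\frac12$, and $\delta=\log4$.
\end{itemize}
\end{lemma}
\begin{proof}
Each $S_\alpha$ satisfies \eqref{tp}, since the right side vanishes. The
Cauchy--Binet formula gives \eqref{tp} for products, and also i). For ii), let
$a(\cdot)=\sum_{z\le z_1}K(\cdot,z)Z_0(z)$ and
$\tilde a(\cdot)=\sum_{z\ge z_1}K(\cdot,z)\tilde Z_0(z)$. Then
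\[
Z_t(y')\tilde Z_t(y)\le4a(y')\tilde a(y)\le4a(y)\tilde a(y')\le4Z_t(y)\tilde Z_t(y').
\qedhere
\]
\end{proof}

The \emph{cluster} of $(i,s)$ is the connected component of $i$ in the set formed
by $i$ and the sites that ring during $(s-1,s]$. Let $N_{i,s}$ be the number of
rings in the cluster during this time. It has an exponential tail. A walker which
is at $i$ at some time in $(s-1,s]$ meets at most $N_{i,s}$ further rings down to
time $s-1$.

\section{A priori estimates}\label{s:apriori}
From now on $\theta$ ranges over a compact interval $\Theta\subset(0,\infty)$.
Constants $c,C>0$ may depend on $\Theta$ and $k$. Until Section \ref{ss:proofs} all
solutions are flat, and we often drop the superscript $\theta$.

\subsection{Concentration}
\begin{proposition}[Square-root concentration]\label{p:conc}
Let $a(t)=\E h^\theta_t(0)$. The limit $\Lambda(\theta)=\lim a(t)/t$ exists and is
convex, and $0<\Lambda(\theta)\le\min(\theta,\cosh\theta-1)$. Moreover
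\begin{gather}
\PP\big(|h_t(y)-\theta y-a(t)|>u\big)\le2e^{-cu^2/(t+u)},\label{conc}\\
|a(s+t)-a(s)-a(t)|\le C(1+\sqrt s)\log(2+t),\label{nearadd}\\
|a(t)-t\Lambda|\le C(1+\sqrt t)\log(2+t).\label{rate}
\end{gather}
\end{proposition}
\begin{proof}
For a finitely supported probability vector $m$, let
$F_s(m)=\E\log\langle m,Z_s\rangle$ and $\delta_\alpha=F_s(mS_\alpha)-F_s(m)$. We
may add a short time interval at either end of $[0,s]$. This gives
\begin{equation}\label{twoends}
\partial_sF_s(m)=\int\delta_\alpha\,d\alpha=\E\int\log\big(1+\mu(i)\zeta\big)\,d\alpha ,
\end{equation}
where $\zeta=Be^\theta+(1-B)e^{-\theta}-1$ and $\mu$ is the probability vector
proportional to $(mK_{0,s})(i)e^{\theta i}$. By concavity of the logarithm and the
symmetry of $B$, the right side lies between
\[
\E\log(1+\zeta)=\tfrac12\E\log\big(1+4B(1-B)\sinh^2\theta\big)>0
\quad\text{and}\quad\E\zeta=\cosh\theta-1 .
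\]
Since $Z_s$ is increasing, $Z_s(\cdot-1)\le S_\alpha Z_s\le Z_s(\cdot+1)$. Also
$Z_s(\cdot\pm1)$ has the law of $e^{\pm\theta}Z_s$. Hence $|\delta_\alpha|\le\theta$.
Next let $\nu(i)=m(i)Z_s(i)/\langle m,Z_s\rangle$. Then
\[
\langle m,S_\alpha Z_s\rangle/\langle m,Z_s\rangle\ge1-\nu(i)+\nu(i)B\ge B^{\nu(i)},
\]
so $\int\delta_\alpha^-\,d\alpha\le\E|\log B|$. Together with \eqref{twoends} this
gives $\int\delta_\alpha^2\,d\alpha\le C$.

The process $u\mapsto F_{t-u}(K_{t-u,t}(y,\cdot))$ is the Doob martingale of
$h_t(y)$. Its jumps are at most $\theta$ and its predictable quadratic variation
is at most $Ct$. Freedman's inequality \cite{Fr} gives \eqref{conc}.

Up to an error $\max_z|h_s(z)-\theta z-a(s)|$, taken over the support of
$K_{s,s+t}(0,\cdot)$, the variable $h_{s+t}(0)-a(s)$ is a flat solution run for time
$t$. This and \eqref{conc} give \eqref{nearadd}. The limit exists by the nearly
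additive lemma of \cite{dBE}, and \eqref{rate} follows by summing \eqref{nearadd}
over dyadic scales. Convexity is inherited from $\theta\mapsto h^\theta_t(0)$.
Finally $\Lambda\le\theta$ because $h_t(0)/\theta$ is at most a Poisson$(t)$ variable.
\end{proof}

Let $\varkappa=\Lambda''$, a measure on $(0,\infty)$ of mass at most one. The bounds
on $\Lambda$ show that it is not linear on any interval $(0,\theta)$. Thus the
support of $\varkappa$ accumulates at $0$, and
$\Lambda(\theta)>2\Lambda(\theta/2)$.

\subsection{Large energies}
We call the increments $h_t(i+1)-h_t(i)$ \emph{gaps}. Let $\beta(\theta)$ be the
infimum of all $b>0$ such that
\[
\PP\big(h^\theta_t(1)-h^\theta_t(0)>t^b\big)=O(t^{-A})\qquad\text{for every }A.
\]
By Lemma \ref{l:order} i) the function $\beta$ is non-decreasing, and
$\beta\le1/2$ by \eqref{conc}.

\begin{lemma}[Reduction of gaps]\label{l:gap}
If $\theta<\theta'$ and $\varkappa((\theta,\theta'))>0$, then
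$\beta(\theta)\le\frac23\beta(\theta')$. Hence $\beta(\theta)\le(2/3)^l$ if the
support of $\varkappa$ has at least $l$ points in $(\theta,\infty)$.
\end{lemma}
\begin{proof}
Choose $u$ with $\Lambda'(\theta+)<u<\Lambda'(\theta'-)$, and let $T=t^{2/3}$.
Start flat solutions of slopes $\theta$ and $\theta'$ afresh at time $t-T$. The
following statements fail with probability $O(t^{-A})$ for every $A$.

By \eqref{chernoff} and Proposition \ref{p:conc}, the $\theta$-polymer from $(1,t)$
ends to the right of $\lfloor uT\rfloor$ with probability at most $e^{-cT}$.
Likewise the $\theta'$-polymer from $(0,t)$ ends to the left of this site with
probability at most $e^{-cT}$. On $[-3T,3T]$ the profile $h^\theta_{t-T}$ is within
$t^{0.6}$ of a line of slope $\theta$. Using it as initial condition at time $t-T$
therefore multiplies the first probability by at most $\exp(2t^{0.6})$.

By Lemma \ref{l:order} ii), the gap of $h^\theta_t$ exceeds a gap of slope
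$\theta'$ and age $T$ by at most $\log4$.
\end{proof}

We shall prove in the end that $\beta=0$ for the slopes of interest. Before that
we must work with small positive $\beta$, and we build this into the notation.

\begin{definition}[High probability]\label{d:whp}
Call $\Theta$ \emph{$b$-regular} if $\beta(\theta)<b$ for some $\theta>\max\Theta$.
Consider events depending on a large number $n$, on $\theta\in\Theta$ and on further
parameters. They hold \emph{with high probability} (w.h.p.) if for every $A$ there
is $b>0$, not depending on $\Theta$, with the following property. For each
$b$-regular $\Theta$ and all large $n$, the events fail with probability at most
$n^{-A}$, uniformly in $\theta$ and the other parameters. We write $X\prec\Psi$ if,
for every $\eta>0$, $|X|\le n^\eta\Psi$ w.h.p.
\end{definition}

Each deduction below uses finitely many pairs $(\eta,A)$, so a positive $b$
survives it. We may take unions of polynomially many bad events and replace $n$ by
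a power of $n$. The quantity $|h_t(y)-\theta y|$ is at most $\theta$ times the range
of the walker. Hence heights and gaps have moments polynomial in $n$, and bad
events can be ignored when we take expectations of their powers.

With this notation,
\begin{equation}\label{gaps}
\sup_{|i|\le n,\ 0\le s\le n}\big(h_s(i+1)-h_s(i)+N_{i,s}\big)\prec1 .
\end{equation}
At integer times $s\ge n^{\eta}$ the bound on gaps comes from the definition of
$\beta$, and at smaller integer times it comes from \eqref{conc}. A gap at a
non-integer time is at most a sum of gaps at the preceding integer time, over two
clusters and their boundaries.

\subsection{Response to the marks}
Let $\partial_\alpha=B(1-B)\,\partial/\partial B$ act on the mark of the ring
$\alpha$. From \eqref{Bhat},
\begin{equation}\label{resp}
\partial_\alpha h_t(y)=\Q(\text{the polymer meets }\alpha)\,c_\alpha,
\qquad c_\alpha=\hat B_\alpha-B\in[0,1].
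\end{equation}
Let $V_\alpha\in\{0,1\}$ be determined by the position of $\alpha$ and by the rings
later than $\alpha$. Integration by parts in the marks gives, for a smooth
function $H$ of the heights,
\begin{equation}\label{ibp}
\Big|\E\sum_\alpha V_\alpha\partial_\alpha H\Big|
=\Big|\E\Big[H\sum_\alpha V_\alpha\,2k(1-2B_\alpha)\Big]\Big|
\le2k\,\|H\|_2\Big(\E\sum_\alpha V_\alpha\Big)^{1/2},
\end{equation}
because the terms of the middle sum are orthogonal.

\begin{lemma}[Speed and response]\label{l:speed}
Fix $\eta>0$. There is $c_0>0$ such that for $n^\eta\le t\le n$, w.h.p.,
\begin{equation}\label{speed}
\Q\big(\theta(Y_0-y)\le t(\Lambda+c_0)\big)\le e^{-ct}.
\end{equation}
For $t=n$, w.h.p., the sum of $c_\alpha$ over the rings met by the polymer is at
least $n^{1-\eta}$ with $\Q$-probability at least $1-1/n$.
\end{lemma}
\begin{proof}
Apply \eqref{chernoff} with $\lambda=-\theta/2$ and
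$c_0=\frac12\min_\Theta(\Lambda(\theta)-2\Lambda(\theta/2))$. This gives
\eqref{speed}.

Put $\ell_\alpha=\log(\hat B_\alpha/B)$. This is a gap, so
$\ell_\alpha\le\Gamma:=n^{\eta/2}$ by \eqref{gaps}. Along the polymer, $h$ increases
by $\ell_\alpha$ at a right step and decreases at a left step. Its total change is
$\theta Y_0-h_n(y)$. By \eqref{speed}, the sum $R$ of $\ell_\alpha$ over right steps is
at least $c_0n/2$ outside a set of $\Q$-probability $e^{-cn}$.

Since $B\ell_\alpha\le c_\alpha$, we have
$\hat B_\alpha\ell_\alpha\le c_\alpha(1+\ell_\alpha)$. Therefore
\[
1+\hat B_\alpha(e^{\ell_\alpha/\Gamma}-1)\le1+4c_\alpha .
\]
Hence $\Q\exp(R/\Gamma-4\sum c_\alpha)\le1$, where the sum is over the rings met.
Markov's inequality gives the second claim.
\end{proof}

\subsection{Coalescence}
\begin{proposition}[Coalescence]\label{p:coal}
Let $\mu,\mu'$ be the laws of $Y_0$ for the polymers from $(0,T)$ and $(1,T)$. There
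is $b>0$ such that, for $b$-regular $\Theta$ and large $T$,
\[
\E\|\mu-\mu'\|_1\le T^{-1/4}.
\]
\end{proposition}
\begin{proof}
Let $m_s=K_{s,T}(0,\cdot)$ and $m'_s=K_{s,T}(1,\cdot)$. Let $\mu_s,\mu_s'$ be the two
marginals at time $s$, and put $\pi_s=\mu_s'-\mu_s$ and $D=h_T(1)-h_T(0)$. By
\eqref{tp}, the ratio $\mu'_s/\mu_s=e^{-D}m_s'/m_s$ is non-decreasing in the site.
We write $\pi(\alpha)$, $m(\alpha)$, etc.\ for values at the site of $\alpha$ just after
the ring. By \eqref{resp}, $\partial_\alpha D=\pi(\alpha)c_\alpha$.

Take $\eta=1/100$ and $L=T^{1/3}$. We work on the event where the conclusions of
\eqref{gaps} and Lemma \ref{l:speed} hold with this $\eta$, in the region reached by
the walkers.

The signed measure $\pi_s$ evolves under the transition kernel of the polymer. We
can therefore kill the polymer from $(1,T)$ in such a way that its marginal at each
time $s$ is exactly $\pi_s^+$. It survives to time $0$ with probability
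$\|\pi_0\|_1/2$. Hence
\begin{equation}\label{coal1}
\sum_\alpha\pi^+(\alpha)c_\alpha\ge T^{1-\eta}\big(\tfrac12\|\pi_0\|_1-\tfrac1T\big).
\end{equation}

Fix a level $a\in\R$. For $u\in\{T,T-1,\dots\}$ let $z_u$ be the first site with
$m'_u>e^am_u$, and put $z_u=0$ if there is none. For a ring at site $i$ and at a time
in $(u-1,u]$, let
\[
V^a_\alpha=\mathbf 1\{m'(\alpha)>e^am(\alpha),\ |i-z_u|\le2L\}.
\]
Suppose that $|D-a|\le1/T$. Where $m'\ge e^am$ we have $\pi^-\le\mu/T$, and where
$m'\le e^am$ we have $\pi^+\le\mu'/T$.

The tail sums $\sum_{i\ge z}\pi_u(i)$ are non-negative. Their sum over $z$ is the
difference $W_u$ between the means of $\mu_u'$ and $\mu_u$, and $\E W_u=1$ by
translation invariance. For $z_u\le z\le z_u+L$, the tail sum is at least
$\sum_{i>z_u+L}\pi_u^+(i)-1/T$. It follows that
\[
\sum_{|i-z_u|>L}\pi_u^+(i)\le W_u/L+2/T .
\]
In unit time a walker meets at most $T^\eta<L$ rings. Applying this to the killed
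polymer, we obtain on $\{|D-a|\le1/T\}$
\begin{equation}\label{coal2}
\sum_\alpha V^a_\alpha\partial_\alpha D\ge
\sum_\alpha\pi^+(\alpha)c_\alpha-T^\eta\Big(C+\sum_uW_u/L\Big).
\end{equation}

Choose a smooth $\chi:\R\to[0,2]$ with
$\mathbf 1_{[-1/2,1/2]}\le\chi'\le2\cdot\mathbf 1_{[-1,1]}$. Apply \eqref{ibp} to
$V^a$ and $H=T^{-1}\chi(T(D-a))$, using $\E\sum V^a_\alpha\le CLT$. Then sum over
$a\in T^{-1}\Z\cap[0,T^\eta+1]$. Since $0\le D\le T^\eta$, the sum of
$\chi'(T(D-a))$ lies in $[1,6]$. By \eqref{coal1} and \eqref{coal2},
\[
T^{1-\eta}\,\E\|\pi_0\|_1\le CT^\eta\big(T/L+\sqrt{LT}\big)\le CT^{2/3+\eta}.\qedhere
\]
\end{proof}

\section{Diffusive bounds for old profiles}\label{s:diff}
We call a time $T$ \emph{old} if $n^{C_0}\le T\le2n^{C_0}$. In statements about old
times the exponent $C_0$ is chosen together with $b$. It may depend on $\eta$ and
$A$, but not on $\Theta$.

\begin{theorem}[Diffusive increments in time]\label{t:time}
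For old $T$ and $0\le r\le n$, the variable $D=h_{T+r}(0)-h_T(0)-r\Lambda$ satisfies
\[
D\prec\sqrt{1+r}\qquad\text{and}\qquad|\E D|\le1 .
\]
\end{theorem}
The proof is given in Section \ref{s:area}. Because polymers have positive speed,
the bound can be transferred from time to space.

\begin{corollary}[Diffusive increments in space]\label{c:space}
For old $T$ and $|z|\le n$,
\[
f(z):=h_T(z)-h_T(0)-\theta z\prec\sqrt{1+|z|}.
\]
\end{corollary}
\begin{proof}
By translation invariance we may take $z>0$. Start a flat solution $\tilde h$
afresh at time $T$, and let $Y$ be the endpoint of its polymer from $(0,T+t)$. The
law $\Q$ of $Y$ is independent of $f$, and
\[
h_{T+t}(0)-h_T(0)=\tilde h_t(0)+\log\Q e^{f(Y)} .
\]
Fix a small $\eta>0$. By Theorem \ref{t:time} and Proposition \ref{p:conc}, for
$n^\eta\le t\le Cn$, w.h.p.,
\begin{equation}\label{Qf}
|\log\Q e^{f(Y)}|\le n^\eta\sqrt t .
\end{equation}
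By \eqref{speed} there is $c_1\in(0,1)$ such that w.h.p.\ $\Q(Y<c_1t)\le e^{-ct}$. Also
$Y\le2t$ w.h.p.

\emph{Upper bound.} By the pigeonhole principle there is a deterministic
$z_t\in[c_1t,2t]$ such that the event $\{\Q(Y=z_t)\ge1/4t\}$ has probability at least
$1/4t$. This event is independent of $f$. Hence \eqref{Qf} implies
$f(z_t)\le n^\eta\sqrt t+\log4t$ w.h.p.

Given $z$, subtract $z_{z/2}\in[c_1z/2,z]$ from it, and repeat until the remainder is
less than $2n^\eta$. The remainder is handled by \eqref{gaps}. By translation
invariance we obtain, w.h.p.,
\begin{equation}\label{onesided}
f(z')-f(z)\le n^{3\eta}\sqrt{z'-z}\qquad\text{for all }0\le z<z'\le Cn .
\end{equation}

\emph{Lower bound.} For $z\le n^{7\eta}$ use $f(z)\ge-\theta z$. Otherwise take
$t=z/c_1$ and split $\Q e^{f(Y)}$ into three parts. Since $h_T$ is increasing, the part
$Y\le0$ is at most $e^{-\tilde h_t(0)}\le e^{-t\Lambda/2}$. By \eqref{onesided}, the part
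$0<Y<z$ is at most $\exp(n^{3\eta}\sqrt z-ct)$, and the part $Y\ge z$ is at most
$\exp(f(z)+n^{3\eta}\sqrt{2t})$. The first two are negligible compared with the lower
bound in \eqref{Qf}. Thus $f(z)\ge-Cn^{3\eta}\sqrt z$.
\end{proof}

\section{Application to current fluctuations}\label{s:current}

\subsection{The upper bound for flat data}
Define
\begin{equation}\label{eps}
\eps_n(\theta)=\inf\big\{u>0:\ nu^2\,\varkappa([\theta-u,\theta+u])\ge1\big\}.
\end{equation}
This function of $\theta$ is $1$-Lipschitz and at least $n^{-1/2}$. In this subsection
we write $\eps=\min(\eps_n(\theta),1/\log n)$ and $v=\Lambda'(\theta+)$. For $a>0$ let
$\mathcal P(a)$ be the statement
\[
h^\theta_t(y)-\theta y-t\Lambda(\theta)\prec n^a/\eps\qquad\text{for }0\le t\le n .
\]
By Proposition \ref{p:conc}, $\mathcal P(1/2)$ holds.

\begin{lemma}[Localization]\label{l:loc}
Assume $\mathcal P(a)$ with $0<a\le1/2$. Let $0<\eta<1/4$, $L=n^{a+\eta}\eps^{-2}$,
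$t\le n$ and $z_0=\lfloor y+vt\rfloor$. The following hold w.h.p.
\begin{itemize}
\item[i)] With $\Q$-probability at least $1-1/n$, the polymer from $(y,t)$ stays in
the tube $|Y_s-y-v(t-s)|\le L$.
\item[ii)] Suppose that $|W(z)|\le n^{\eta/4}\sqrt{1+|z-z_0|}$ on the support of
$K_{0,t}(y,\cdot)$. Then $|\log\Q e^{W(Y_0)}|\le Cn^{\eta/4}\sqrt L$. After reweighting by
$e^{W(Y_0)}$, the polymer has $|Y_0-z_0|\le L$ with probability at least $1/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\theta'=\theta\pm\eps/2$. The value of $\eps$ at $\theta'$ is at least half its
value at $\theta$. By \eqref{eps},
\[
0\le n\big(\Lambda(\theta')-\Lambda(\theta)-v(\theta'-\theta)\big)\le2/\eps .
\]
Put $H=n^{a+\eta/2}/\eps$. Apply $\mathcal P(a)$ to $h^\theta_s$, to $h^\theta_t$, and to
the flat solutions of slope $\theta'$ started at time $s$. The formula for the
marginal at time $s$ gives
\[
\Q\exp\big(\tfrac\eps2|Y_s-y-v(t-s)|\big)\le e^{CH}
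\]
for $s=0$ and for all integer values of $t-s$. Since $\eps L=n^{\eta/2}H$, item i)
follows; between these times we use \eqref{gaps}.

For $|z-z_0|>L$ we have $|W(z)|\le\eps|z-z_0|/4$. These sites contribute at most
$e^{CH-\eps L/4}$ to $\Q e^{W(Y_0)}$. The other sites contribute an amount whose logarithm
is $O(n^{\eta/4}\sqrt L)=o(\eps L)$. This proves ii).
\end{proof}

\begin{proposition}[Fluctuations of flat solutions]\label{p:flat}
$\mathcal P(a)$ holds for every $a>0$.
\end{proposition}
\begin{proof}
We show that $\mathcal P(a)$ implies $\mathcal P(a/2)$. Note that $3L+1\le n^2$. We use
Section \ref{s:diff} with $n^2$ in place of $n$, and choose $T$ so that $T$ and $T+t$
are both old.

Start a flat solution $\tilde h$ afresh at time $T$, and let
$X(y)=\tilde h_t(y)-\theta y$. By Corollary \ref{c:space}, Lemma \ref{l:loc} ii) applies to
$W(z)=h_T(z)-h_T(z_0)-\theta(z-z_0)$. It gives, w.h.p.,
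\begin{equation}\label{XR}
X(y)=\big[h_{T+t}(y)-\theta y\big]-\big[h_T(z_0)-\theta z_0\big]+O(n^{\eta/4}\sqrt L).
\end{equation}
Take expectations. By the bound on $\E D$ in Theorem \ref{t:time},
\[
\E X(y)=t\Lambda+O(n^{\eta/4}\sqrt L).
\]
Next compare \eqref{XR} at $y$ and at $y'=y+\lceil3L\rceil$. By Corollary
\ref{c:space}, used at both times, $X(y')-X(y)=O(n^{\eta/4}\sqrt L)$ w.h.p.

By Lemma \ref{l:loc} i), restricting the paths to their tubes changes $X(y)$ and $X(y')$
by at most $1$, w.h.p. The two tubes are disjoint, so the restricted variables are
independent and identically distributed. Hence $X(y)$ is w.h.p.\ within
$O(n^{\eta/4}\sqrt L)$ of a median, and therefore of its mean. Since
$n^{\eta/4}\sqrt L=n^{a/2+3\eta/4}/\eps$ and $\eta$ is arbitrary, $\mathcal P(a/2)$ follows.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}
Now $h$ denotes the solution with the product initial data of Section
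\ref{s:model}, and $\theta=2\sigma\rho$.

\begin{proof}[Proof of Theorem \ref{t:flux}]
The difference $|h_t(0)-h^\theta_t(0)|$ is at most the maximum of $|h_0(z)-\theta z|$ over
the range of the walker. This is $o(t)$ in probability. Hence
\[
j(\rho)=-\Lambda(2\sigma\rho)/2\sigma .
\]
Suppose that $\varkappa$ vanishes near $\theta$, so that $\eps=1/\log n$ for large $n$.
Take $\eta=1/10$. There is $b_1>0$, independent of $\theta$, such that the following
hold whenever $\{\theta\}$ is $b_1$-regular.

By Proposition \ref{p:flat}, $H=h^\theta_n(0)-n\Lambda$ satisfies $\|H\|_2\le n^\eta$. By
Lemma \ref{l:loc} with $a=\eta$, the polymer stays in a deterministic tube of
half-width $n^{3\eta}$. Let $V_\alpha$ be the indicator of this tube. By \eqref{resp} and
Lemma \ref{l:speed}, the left side of \eqref{ibp} is at least $n^{1-\eta}/2$. The right
side is at most $Cn^{1/2+5\eta/2}$. This is a contradiction.

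Let $\theta_*=\sup\{\theta:\beta(\theta)<b_1\}$ and $\rho_*=\theta_*/2\sigma$. We have shown
that $\Lambda$ is strictly convex on $(0,\theta_*)$. Choose $l$ with $(2/3)^l<b_1$. The
support of $\varkappa$ accumulates at $0$, so Lemma \ref{l:gap} gives $\theta_*>0$. The same
lemma shows that the support has fewer than $l$ points in $(\theta_*,\infty)$.
\end{proof}

By strict convexity and Lemma \ref{l:gap}, $\beta=0$ on $(0,\theta_*)$. Every compact
$\Theta\subset(0,\theta_*)$ is therefore $b$-regular for all $b>0$. On such $\Theta$ the
estimates above are unconditional.

\begin{proof}[Proof of Theorem \ref{t:main}]
We have $y_t=-\lfloor vt\rfloor$ and
$-2\sigma\bar J_t=h_t(y_t)-\theta y_t-t\Lambda$.

\emph{Upper bounds.} The function $W(z)=h_0(z)-\theta z$ satisfies
$W(z)\prec\sqrt{1+|z|}$. Apply Proposition \ref{p:flat} and Lemma \ref{l:loc} ii) with $n=t$
and $a$ arbitrarily small. We get
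\begin{equation}\label{upper}
\|\bar J_t\|_p\le t^{o(1)}/\eps_t(\theta),
\end{equation}
uniformly on compact subsets of $(0,\theta_*)$. If $\Lambda''(\theta)$ exists, then
$\eps_t(\theta)\ge ct^{-1/3}$, and b) follows. If moreover $\Lambda''(\theta)\neq0$, the support
of $\varkappa$ accumulates at $\theta$ from the right. Then $\theta<\theta_*$, and we have the
upper bounds in a).

\emph{Lower bound in a).} Let $s_t(\theta)=\inf_{u\in\R}\E|h_t(y_t)-u|$. For a site $y$ and an
integer $L\ge1$ write
\[
\Delta=h_t(y+L)-h_t(y),\qquad\Delta_0=h_0(z+L)-h_0(z),\qquad z=y+\lfloor vt\rfloor .
\]
By translation invariance and the central limit theorem,
\begin{equation}\label{transport}
\E|\Delta-\Delta_0|\le2s_t(\theta),\qquad\inf_{u\in\R}\E|\Delta_0-u|\ge c\sqrt L .
\end{equation}
Let $\kappa=\Lambda''(\theta)>0$, $\delta=t^{-1/3+\eta}$ and $L\le t^{2/3}$. Put
$z_1=\lceil y+t(v+\kappa\delta/2)\rceil$. By Lemma \ref{l:loc} ii), w.h.p.\ the $h$-polymer from
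$y+L$ ends to the left of $z_1$ with probability at least $1/2$.

For $|\theta'-\theta|\le\delta$ we have $\eps_t(\theta')\ge c(t\delta)^{-1/2}$. The errors in
Proposition \ref{p:flat} at these slopes are thus $\prec t^{1/3+\eta/2}$, which is much less
than $t\delta^2=t^{1/3+2\eta}$. Apply \eqref{chernoff} at slope $\theta+\delta$ with
$\lambda=-\delta/2$. The flat polymer of this slope from $y$ ends to the left of $z_1$ with
probability at most $\exp(-(1+o(1))\kappa t\delta^2/8)$.

By Lemma \ref{l:order} ii), w.h.p.\ $\Delta\le\Delta'+\log4$, where
$\Delta'=h_t^{\theta+\delta}(y+L)-h_t^{\theta+\delta}(y)$. Since $\E(\Delta'-\Delta)=\delta L$, we get
$\E|\Delta'-\Delta|\le\delta L+C$. But $\Delta'$ is independent of $\Delta_0$, so
\eqref{transport} gives
\[
c\sqrt L\le\delta L+C+2s_t(\theta).
\]
Take $L=\lfloor c'\delta^{-2}\rfloor$ with $c'$ small. Then $s_t(\theta)\ge ct^{1/3-\eta}$, which
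completes a).

\emph{Proof of c).} Write $\eps(\theta)=\eps_t(\theta)$, and let $\Theta=2\sigma I$. By strict
convexity, $\eps\to0$ uniformly on $\Theta$. By \eqref{eps},
\begin{equation}\label{balls}
\frac{t\,\varkappa((\theta-\eps,\theta+\eps))}{\eps}\le\eps^{-3}
\le\frac{t\,\varkappa([\theta-\eps,\theta+\eps])}{\eps}.
\end{equation}
Since $\eps\ge t^{-1/2}$, for every $u$ we have
\begin{equation}\label{logint}
\int_\Theta\frac{\mathbf 1\{|\theta-u|\le2\eps(\theta)\}}{\eps(\theta)}\,d\theta\le C\log t .
\end{equation}
By Fubini's theorem $\int_\Theta\eps^{-3}\le Ct\log t$. With \eqref{upper}, this is the upper
bound.

Let $\Theta'$ be the middle third of $\Theta$. If $|\theta-u|<\eps(u)/2$, the Lipschitz property
gives $|\theta-u|<\eps(\theta)\le\frac32\eps(u)$. The left inequality in \eqref{balls} and strict
convexity then give
\begin{equation}\label{epslow}
\int_{\Theta'}\eps^{-3}\ge ct .
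\end{equation}

Fix $\theta_0\in\Theta'$ and write $\eps=\eps(\theta_0)$. Take
$\theta\in[\theta_0-2\eps,\theta_0-\eps)$ and $\theta'\in(\theta_0+\eps,\theta_0+2\eps]$. Build both
solutions from the same rings and the same $\xi_i$, and mark the quantities for $\theta'$ with a
prime. By Lemma \ref{l:order} i), $\Delta'\ge\Delta$, so $\E|\Delta'-\Delta|\le4\eps L$.

Moreover $t(v'-v)\ge\eps^{-2}$. For $L=\lfloor c'\eps^{-2}\rfloor$ the variables $\Delta_0$ and
$\Delta_0'$ therefore involve disjoint sets of sites, and are independent. With $c'$ small,
\eqref{transport} gives
\[
s_t(\theta)+s_t(\theta')\ge c/\eps .
\]
Hence $s_t\ge c/2\eps$ throughout one of the two intervals, and
\[
\eps(\theta_0)^{-3}\le\frac{C}{\eps(\theta_0)}\int_{|\theta-\theta_0|\le2\eps(\theta_0)}s_t(\theta)^3\,d\theta .
\]
Integrate over $\theta_0\in\Theta'$. By \eqref{logint} and \eqref{epslow},
$\int_\Theta s_t^3\ge ct/\log t$. Since $s_t^2\le\Var h_t(y_t)$, the proof is complete.
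\end{proof}

\section{The area identity and proof of the diffusive bound}\label{s:area}
In this section we prove Theorem \ref{t:time}. Only the results of Sections
\ref{s:model} and \ref{s:apriori} are used.

\subsection{Moving an inserted ring}
Shift time so that the flat solution $Z_s$ starts at $s=-T$. Fix an integer $p\ge1$ and let
$G(u)=u^{2p}$. For $-T\le s\le0$ put
\[
m_s=K_{s,0}(0,\cdot),\qquad m_s'=K_{s,r}(0,\cdot).
\]
For a positive vector $Z$ let $\varphi_s(Z)=\log\langle m_s,Z\rangle$ and
$\psi_s(Z)=\log\langle m'_s,Z\rangle$. Put $D_s(Z)=\psi_s(Z)-\varphi_s(Z)-r\Lambda$. Then
$D=D_s(Z_s)$ for every $s$. On the cone of positive vectors consider the one-form
\[
\omega_s=G'(D_s)\,d\psi_s,\qquad d\omega_s=-G''(D_s)\,d\varphi_s\wedge d\psi_s .
\]
Writing $[Z,Z']$ for the oriented straight segment from $Z$ to $Z'$, define
\[
\cA(s)=\E\int d\alpha\int_{[Z_s,S_\alpha Z_s]}\omega_s .
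\]
All these expressions involve only the finitely many sites near the supports of $m_s$ and
$m'_s$. The number of such sites and the oscillations of $\varphi_s,\psi_s$ have moments of all
orders. We may therefore differentiate in $s$ and $r$ by considering a single ring in a short
time interval.

Let $\alpha=(i,B)$ and $\alpha'=(i+1,B')$ be rings on adjacent sites. For a non-decreasing positive
$Z$, write $S_\alpha Z=Z+d\,e_i$ and $S_{\alpha'}Z=Z+d'e_{i+1}$. In the plane through $Z$ spanned by
$e_i$ and $e_{i+1}$, with origin at $Z$, consider the points
\begin{gather*}
P_1=S_\alpha Z=(d,0),\qquad P_2=S_{\alpha'}Z=(0,d'),\qquad O=(d,d'),\\
P_{12}=S_\alpha S_{\alpha'}Z=(d+Bd',d'),\qquad P_{21}=S_{\alpha'}S_\alpha Z=(d,d'+(1-B')d).
\end{gather*}
Let $\triangle=[O,P_{12},P_1]$ and $\triangle'=[O,P_{21},P_2]$ be the two oriented triangles. On both
of them, the coordinates $i$ and $i+1$ of the configuration lie in $[Z(i-1),Z(i+2)]$.

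\begin{lemma}[Area identity]\label{l:area}
With $Z=Z_s$, and with the integral taken over pairs $(\alpha,\alpha')$ as above,
\[
\cA'(s)=\E\iint d\alpha\,d\alpha'\Big(\int_\triangle d\omega_s+\int_{\triangle'}d\omega_s\Big).
\]
\end{lemma}
\begin{proof}
Let $K=K_{s,s+\delta}$. Then $Z_{s+\delta}=KZ_s$, and $\omega_s$ is the pull-back of
$\omega_{s+\delta}$ by $K$. Hence $\cA'(s)$ is the expectation of
\[
\iint d\alpha\,d\alpha'\Big(\int_{[S_{\alpha'}Z,\,S_\alpha S_{\alpha'}Z]}\omega_s
-\int_{[S_{\alpha'}Z,\,S_{\alpha'}S_\alpha Z]}\omega_s\Big),
\]
where the integral is now over all ordered pairs.

If the two sites are at distance at least two, the maps commute and the term vanishes. If the
sites coincide, the second segment is a point and the first is $[S_{\alpha'}Z,S_\alpha Z]$. This is
antisymmetric in $(\alpha,\alpha')$ and integrates to zero.

For adjacent sites, the two orders together give the closed polygon
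$P_2\to P_{12}\to P_1\to P_{21}\to P_2$. The point $O$ lies on the lines $P_2P_{12}$ and $P_1P_{21}$. So
this polygon equals $\partial\triangle+\partial\triangle'$ as a chain, and Stokes' theorem applies.
\end{proof}

\subsection{A decreasing family of zonoids}
The \emph{zonoid} generated by finitely many vectors $u_l\in[0,\infty)^2$ is the Minkowski sum of the
segments $[0,u_l]$. It does not change when a generator is split into two positive multiples of
itself. It shrinks when two generators are replaced by their sum.

Fix $m=m_s$ and $m'=m'_s$, and put $w_l=(m(l),m'(l))$. Given a configuration $Z$ and a ring
$\alpha=(i,B)$, let
\[
(M,M')=\sum_l(S_\alpha Z)(l)\,w_l,\qquad\gamma=\log\frac{Z(i+2)}{Z(i-2)} .
\]
Let $\cZ^+$ be the zonoid generated by the vectors $(S_\alpha Z)(l)\,w_l$. Let $\cZ^-$ be the zonoid
generated by the vectors $Z(l)\big((mS_\alpha)(l),(m'S_\alpha)(l)\big)$.

To pass from $\cZ^+$ to $\cZ^-$, split the generator at $i$ into $(1-B)Z(i-1)w_i$ and $BZ(i+1)w_i$. Then
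add these two vectors to the generators at $i-1$ and $i+1$. Thus
$\cZ^-\subset\cZ^+\subset[0,M]\times[0,M']$. Define
\begin{align*}
\Phi_\alpha(Z)&=\int_{\cZ^+\setminus\cZ^-}\frac{dq\,dq'}{(q+e^{-\gamma}M)(q'+e^{-\gamma}M')},\\
\Psi_\alpha(Z)&=\big(|D_s(S_\alpha Z)|+2\gamma\big)^{2p-2}\,\Phi_\alpha(Z).
\end{align*}

\begin{lemma}[Triangles fit into the removed pieces]\label{l:zon}
We have
\[
\Big|\int_\triangle d\omega_s\Big|\le C\big(\Psi_\alpha(Z)+\Psi_\alpha(S_{\alpha'}Z)\big).
\]
The same holds for $\triangle'$, with $\alpha$ and $\alpha'$ exchanged.
\end{lemma}
\begin{proof}
The second statement is the mirror image of the first. Put $\tilde Z=S_{\alpha'}Z$ if $d'\ge0$, and
$\tilde Z=Z$ if $d'<0$. Let $M,M',\gamma,\cZ^\pm$ refer to $\tilde Z$ and $\alpha$. Set
\[
u=B\tilde Z(i+1)w_i,\qquad u'=\tilde Z(i+1)w_{i+1},\qquad\lambda=|d'|/\tilde Z(i+1)\in[0,1].
\]
Let $\triangle_*$ be the image of $\triangle$ under the linear map
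$(\langle m,\cdot\rangle,\langle m',\cdot\rangle)$. If $d'\ge0$, the vertex $P_{12}$ is sent to $(M,M')$, and
\[
\triangle_*=(M,M')-\lambda\conv\{0,u,u+u'\}.
\]
If $d'<0$, the vertex $P_1$ is sent to $(M,M')$, and the same formula holds with $u$ and $u'$ exchanged.
In both cases, for one choice of $u''\in\{u,u'\}$,
\[
\triangle_*\subset P+\conv\{0,u'',u+u'\},\qquad P=(M,M')-u-u' .
\]
We may assume that $u$ and $u'$ are linearly independent, since otherwise the integral vanishes.

Write $\cZ^+=R+[0,u]+[0,u']$, where $R$ is the zonoid of the remaining generators. Then
$\cZ^-\subset R+[0,u+u']$. Choose a linear form $\ell$ with $\ell(u+u')=0$ and $\ell(u'')>0$, and let $P_0$
maximize $\ell$ on $R$. The triangle $P_0+\conv\{0,u'',u+u'\}$ lies in $\cZ^+$. On its interior,
$\ell>\ell(P_0)\ge\max_{\cZ^-}\ell$, so its interior misses $\cZ^-$.

The point $P$ is the sum of the generators of $R$, so $P_0\le P$ coordinatewise. The density in
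$\Phi_\alpha$ is decreasing in both coordinates. Its integral over $\triangle_*$ is therefore at most
$\Phi_\alpha(\tilde Z)$.

On $\triangle$, the functions $\varphi_s$ and $\psi_s$ differ by at most $\gamma$ from their values at
$S_\alpha\tilde Z$. In particular $q\ge e^{-\gamma}M$ and $q'\ge e^{-\gamma}M'$ on $\triangle_*$. Hence
\[
\int_\triangle|d\varphi_s\wedge d\psi_s|=\int_{\triangle_*}\frac{dq\,dq'}{qq'}\le4\Phi_\alpha(\tilde Z).
\]
Also $|G''(D_s)|\le C(|D_s(S_\alpha\tilde Z)|+2\gamma)^{2p-2}$ on $\triangle$.
\end{proof}

The next lemma removes the auxiliary ring $\alpha'$.

\begin{lemma}[Cost of one more ring]\label{l:ins}
Let $s\ge-T+1$, $F\ge0$ and $B\sim\mathrm{Beta}(2k,2k)$ independent of $Z_s$. Then
\[
\E F(S_{(l,B)}Z_s)\le\E\big[N_{l,s}F(Z_s)\big].
\]
\end{lemma}
\begin{proof}
Condition on the cluster $U$ of $(l,s)$ and on all rings outside $U\times(s-1,s]$. The two sites adjacent
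to $U$ do not ring during $(s-1,s]$. Hence $Z_s$ depends on the remaining rings only through their word,
that is, the list of their sites and marks in chronological order.

A word of length $N$ has weight proportional to $1/N!$ times the Beta densities of its marks. The only
constraint is that each site of $U\setminus\{l\}$ occurs. Appending $(l,B)$ is injective, preserves the
constraint, and replaces $Z_s$ by $S_{(l,B)}Z_s$. It divides the factor $1/N!$ by the new length.
\end{proof}

\begin{proposition}[Total area]\label{p:total}
Fix $p$, $\eta>0$ and $C_0\ge1$. There is $b>0$ such that, for $b$-regular $\Theta$, large $n$, $r\le n$ and
$n^{C_0}\le T\le3n^{C_0}$,
\[
|\cA(0)-\cA(-T)|\le n^\eta\big(1+\E D^{2p-2}\big).
\]
\end{proposition}
\begin{proof}
For $s\ge-T+1$ combine Lemmas \ref{l:area}, \ref{l:zon} and \ref{l:ins}. The last one applies because
$(m_s,m_s')$ is independent of the rings before time $s$. We get
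\[
|\cA'(s)|\le C\,\E\int d\alpha\,(1+N_{i-1,s}+N_{i+1,s})\,\Psi_\alpha(Z_s).
\]
Integrate in $s$. By Mecke's formula \cite[Theorem 4.1]{LP}, the result is the expectation of a sum over
actual rings $\alpha$. In this sum $Z$ is the configuration just before $\alpha$, and $m,m'$ are the vectors
just after it.

For every actual ring, $D_s(S_\alpha Z)=D$ and $(M,M')=(Z_0(0),Z_r(0))$. The sets $\cZ^+$ and $\cZ^-$ are the
values, just after and just before the ring, of the single monotone family of zonoids generated by
$Z_s(l)(m_s(l),m_s'(l))$. So the sets $\cZ^+\setminus\cZ^-$ are disjoint subsets of $[0,M]\times[0,M']$.

Let $\Gamma\ge1$ be an upper bound for $\gamma$ and for the numbers $N_{i\pm1,s}$, over all rings with
$w_i\neq0$. Then
\[
\sum_\alpha\Phi_\alpha\le\log^2(1+e^\Gamma)\le(1+\Gamma)^2,
\]
and hence
\[
\int_{-T+1}^0|\cA'(s)|\,ds\le C\,\E\big[\Gamma^3(|D|+\Gamma)^{2p-2}\big].
\]
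By \eqref{gaps} we can take $\Gamma\prec1$, with polynomial moments. This gives the required bound for this
range of $s$.

For $s\le-T+1$, $\gamma$ is at most $\theta$ times a constant plus two Poisson variables of mean at most one.
Hence $e^{\gamma}\prec1$, uniformly over the relevant sites. Let $\mu_s'$ be the marginal of the polymer from
$(0,r)$. On $\triangle$ and $\triangle'$, the oscillation of $\varphi_s$ is at most $\gamma$, and that of $\psi_s$ is
at most $e^{2\gamma}(\mu'_s(i)+\mu_s'(i+1))$. The area is at most the product of these oscillations, and their
sum over $i$ is $\prec1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:time}}
Fix $p$ and $\eta$, and let $\tau=n^{10p}$. We take $C_0$ large in terms of $p$, and then $b$ small. We write
$D_{T'}$ for $D$ when the flat solution starts at time $-T'$, where $T\le T'\le T+\tau$. The same rings are used
for all $T'$. By \eqref{gaps}, $\|D_{T'}\|_{8p}\le n^2$.

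\emph{The final time.} The kernel $K_{0,r}$ is independent of $Z_0$, and its law is homogeneous in time.
Therefore
\[
\partial_r\E G(D)=\E\int\big[G\big(D+\psi_0(S_\alpha Z_0)-\psi_0(Z_0)\big)-G(D)\big]d\alpha-\Lambda\,\E G'(D).
\]
If $\alpha$ is not at site $0$, then $\varphi_0$ is constant on $[Z_0,S_\alpha Z_0]$, and the bracket equals the
integral of $\omega_0$ over this segment. If $\alpha$ is at site $0$, the two differ by at most
$C\Gamma^2(|D|+\Gamma)^{2p-2}$, with $\Gamma=1+h_0(1)-h_0(-1)\prec1$.

\emph{The initial time.} Let $\mu$ and $\mu'$ be the laws at time $-T'$ of the polymers from $(0,0)$ and $(0,r)$. As in
\eqref{twoends}, a ring inserted at this time changes $\varphi$ by $\log(1+\mu(i)\zeta)$ and $\psi$ by
$\log(1+\mu'(i)\zeta)$. Here $e^{-\theta}\le1+\zeta\le e^\theta$. Put
\[
\vartheta_{T'}=\int\log(1+\mu'(i)\zeta)\,d\alpha,\qquad|\vartheta_{T'}|\le C .
\]
Then
\[
\cA(-T')=\E[G'(D_{T'})\vartheta_{T'}]+O(1+\E D_{T'}^{2p-2}).
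\]
Together with the previous step and Proposition \ref{p:total}, this gives
\begin{equation}\label{ode}
\partial_r\E G(D_{T'})\le\E\big[G'(D_{T'})(\vartheta_{T'}-\Lambda)\big]+Cn^\eta\big(1+\E D_{T'}^{2p-2}\big).
\end{equation}

\emph{Averaging over the age.} As $T'$ increases, $D_{T'}$ is a jump process. Its expected variation per unit time is at
most $C\,\E\|\mu-\mu'\|_1$. The law $\mu'$ is a mixture of the endpoint laws of the polymers from $(y,0)$, with $y$ in the
support of $K_{0,r}(0,\cdot)$. This support is independent of the rings before time $0$. Proposition \ref{p:coal}
therefore gives
\begin{equation}\label{frozen}
\E|D_{T'}-D_T|\le C\tau nT^{-1/4}.
\end{equation}
Interpolate with the bound on $\|D_{T'}\|_{8p}$. If $C_0$ is large in terms of $p$, we get
\begin{equation}\label{frozen2}
\E|G'(D_{T'})-G'(D_T)|+\E|G(D_{T'})-G(D_T)|\le1 .
\end{equation}

Let $\psi^{T'}$ be the height at $(0,r)$ when the flat solution starts at time $-T'$. The process
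$\psi^{T'}-\int_T^{T'}\vartheta_u\,du$ is a martingale in $T'$, for the filtration generated by the rings after $-T'$.
Moreover $\psi^{T+\tau}-\psi^T$ lies between the extreme values of $h(z)-\theta z$, where $h$ is a flat solution of age
$\tau$ and $z$ ranges over the support of $K_{-T,r}(0,\cdot)$. By Proposition \ref{p:conc},
\[
\|\psi^{T+\tau}-\psi^T-\tau\Lambda\|_2\le C\sqrt\tau\log T .
\]
Consequently
\begin{align*}
\frac1\tau\Big|\int_T^{T+\tau}\E\big[G'(D_T)(\vartheta_{T'}-\Lambda)\big]dT'\Big|
&=\frac1\tau\Big|\E\big[G'(D_T)(\psi^{T+\tau}-\psi^T-\tau\Lambda)\big]\Big|\\
&\le Cn^{4p}\tau^{-1/2}\log T\le1 .
\end{align*}

\emph{Conclusion.} Let $g(r)=\tau^{-1}\int_T^{T+\tau}\E G(D_{T'})\,dT'$. By \eqref{ode}, \eqref{frozen2}, the last display
and H\"older's inequality,
\[
g'(r)\le Cn^\eta\big(1+g(r)\big)^{1-1/p},\qquad g(0)=0 .
\]
Thus $g(r)\le Cn^{p\eta}(1+r)^p$. By \eqref{frozen2} the same bound holds for $\E D_T^{2p}$. Hence
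\[
\PP\big(|D_T|>n^\eta\sqrt{1+r}\big)\le Cn^{-p\eta},
\]
and $p$ can be taken as large as we wish.

Finally, the average of $\E D_{T'}$ over $T'\in[T,T+\tau]$ equals
\[
\frac1\tau\int_0^r\big(a(T+\tau+u)-a(T+u)-\tau\Lambda\big)du=O\big(n\tau^{-1/2}\log T\big),
\]
by \eqref{nearadd} and \eqref{rate}. With \eqref{frozen} this gives $|\E D_T|\le1$. \qed

\end{document}
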